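\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{R})}
\newcommand{\GL}{\mathrm{GL}(2,\mathbb{R})}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title[Hyperbolicity and Monotonicity of Trace Maps]{Hyperbolicity and Monotonicity of the Sturmian Trace Maps at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the trace maps associated with Sturmian Hamiltonians. For every positive coupling constant we prove that their bounded orbits are uniformly hyperbolic and that the line of initial conditions is uniformly transversal to the stable directions, with constants that do not depend on the frequency. The same method shows that, for every irrational frequency, the Hausdorff dimension of the spectrum is a non-increasing function of the coupling constant. For the Fibonacci Hamiltonian this function is strictly decreasing, and the Lyapunov exponent of every periodic orbit of the trace map is non-decreasing in the coupling constant.
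\end{abstract}

\maketitle

\section{Introduction}

Sturmian Hamiltonians are the standard one-dimensional models of quasicrystals. They act on $\ell^2(\Z)$ by
$$
[H_{\alpha,V,\omega}u](n)=u(n+1)+u(n-1)+V\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\,u(n),
$$
with coupling constant $V>0$, irrational frequency $\alpha\in(0,1)$, and phase $\omega$. The spectrum $\Sigma_{\alpha,V}$ is independent of the phase and is a Cantor set of measure zero \cite{BIST}. It is governed by a sequence of polynomial maps $T_{a_1},T_{a_2},\dots$ of a cubic surface $S_V$, where $\alpha=[0;a_1,a_2,\dots]$. The Fibonacci Hamiltonian is the case $a_n\equiv1$, in which a single map is iterated.

The Fibonacci trace map was shown to be hyperbolic by Casdagli \cite{Cas} for $V\ge16$, by Damanik and Gorodetski \cite{DG09} for small $V$, and by Cantat \cite{Can} for all $V>0$. Spectral applications also require that a certain line $\ell_V\subset S_V$ be transversal to the stable manifolds. This is contained in \cite{Cas,DG09} for large and small $V$, and it was proved for all $V$ by Damanik, Gorodetski, and Yessen \cite{DGY}. Cantat's theorem covers periodic continued fractions as well; see \cite{Gi,Mei} for applications.

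For other frequencies the dynamics is non-stationary, and the maps involved may have arbitrarily large degree. Liu, Qu, and Wen \cite{LQW} obtained distortion estimates and dimension formulas for all frequencies when $V\ge24$. Luna \cite{L1} studied frequencies of bounded type at small coupling. The combinatorics of the spectral bands is known for all couplings by work of Band, Beckus, and Loewy \cite{BBL}.

We prove two results. The first extends the hyperbolicity and transversality statements of \cite{DG09,Can,DGY} to all couplings and all sequences $(a_n)$, bounded or not. The rate of expansion is at least that of the denominators of the continued fraction, and the constants depend only on $V$.

The second result is that the hyperbolicity becomes stronger as $V$ grows. In particular, $\dim_H\Sigma_{\alpha,V}$ is non-increasing in $V$ for every $\alpha$. To our knowledge this was open even for the Fibonacci Hamiltonian; see the problems in \cite[Section~8]{DEG}. In that case we obtain the monotonicity of all four spectral characteristics studied in \cite{DGY}.

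Both proofs use the light cone in $\mathfrak{sl}(2,\R)$, and several ingredients come from elsewhere. The fact that energy derivatives of transfer matrices lie in this cone is behind the Deift--Simon inequality \cite{DS} and the theory of monotonic cocycles \cite{AK}. The deformations in Lemma~\ref{l.twist} are Goldman's twist flows \cite{Go}. Sign arguments for deformations of surface groups are familiar from Lorentzian geometry \cite{DGK}. The description of a periodic spectrum by the critical values of its discriminant is due to Marchenko and Ostrovskii \cite{MO}. Lemma~\ref{l.energy} is an infinitesimal counterpart of Hamilton's theorem \cite{H} that conformal self-maps of the disk do not lower the dimension of boundary sets which they send to the circle.

Unpublished work on a cone field common to all the maps $T_a$ is mentioned in \cite[Appendix~B]{L2} and \cite[Section~3]{KL}. We have not seen that work. It may overlap with Theorem~\ref{t.main}, and we claim no priority for the existence of a common cone field.

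Section~\ref{s.back} collects the known results that we use and states the new ones. Section~\ref{s.bounded} locates the bounded orbits. In Section~\ref{s.cone} we define the cone field and formulate the key estimate, Proposition~\ref{p.key}. Hyperbolicity is deduced from it in Section~\ref{s.main}, and the proposition is proved in Section~\ref{s.key}. Section~\ref{s.mono} treats monotonicity.

\section{Background and Main Results}\label{s.back}

\subsection{Description of the Trace Maps and Previous Results}

Given $(x,y,z)\in\R^3$, define a sequence by
\begin{equation}\label{e.t}
t_0=z,\qquad t_1=x,\qquad t_{j+1}=2yt_j-t_{j-1}.
\end{equation}
For an integer $a\ge1$, the \emph{trace map} $T_a$ is
$$
T_a(x,y,z)=(t_{a+1},t_a,y).
$$
Thus $T_1(x,y,z)=(2xy-z,x,y)$, and $T_a$ consists of $a-1$ iterates of $(x,y,z)\mapsto(2xy-z,y,x)$ followed by $T_1$. So $T_a$ is a diffeomorphism of $\R^3$ with Jacobian $\pm1$. It preserves
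\begin{equation}\label{e.G}
G(x,y,z)=x^2+y^2+z^2-2xyz-1=(x-yz)^2-(1-y^2)(1-z^2),
\end{equation}
and hence the surfaces $S_V=\{G=V^2/4\}$. For $V>0$ we have $\nabla G\ne0$ on $S_V$. For $A,B\in\SL$ put
$$
\tau(A,B)=\tfrac12(\Tr AB,\ \Tr B,\ \Tr A).
$$
By the Cayley--Hamilton theorem,
\begin{equation}\label{e.semi}
\tau(B,AB^a)=T_a(\tau(A,B)).
\end{equation}

Let $\mathbf a=(a_n)$ be a one-sided or two-sided sequence of positive integers. An \emph{orbit} is a sequence of points $p_n=(x_n,y_n,z_n)$ with $p_n=T_{a_n}(p_{n-1})$. For $n\le m$ we write
$$
T^{n,m}=T_{a_m}\circ\dots\circ T_{a_{n+1}},
$$
and we denote by $q_{n,m}$ the denominator of $[0;a_{n+1},\dots,a_m]$. That is, $q_{n,n-1}=0$, $q_{n,n}=1$, and $q_{n,m+1}=a_{m+1}q_{n,m}+q_{n,m-1}$. Note that $q_{n,m}\ge\varphi^{m-n-1}$, where $\varphi=\frac{1+\sqrt5}2$. We abbreviate $q_n=q_{0,n}$.

For $\alpha=[0;a_1,a_2,\dots]$ and $E\in\R$, let
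$$
M_{-1}=\begin{pmatrix}1&-V\\0&1\end{pmatrix},\qquad
M_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\qquad
M_{n+1}=M_{n-1}M_n^{a_{n+1}},
$$
and $\Delta_n(E,V)=\frac12\Tr M_n$. The points $p_n=\tau(M_{n-1},M_n)$ form an orbit with $y_n=\Delta_n(E,V)$. It starts at
$$
\ell_V(E)=\Big(\frac{E-V}2,\frac E2,1\Big)\in S_V.
$$
We also write $\ell_V$ for the line formed by these points.

\begin{Thm}[Bellissard--Iochum--Scoppola--Testard \cite{BIST}]\label{t.bist}
For $n\ge1$, $M_n$ is the transfer matrix of $H_{\alpha,V,0}$ across the sites $1,\dots,q_n$. Moreover, $E\in\Sigma_{\alpha,V}$ if and only if the sequence $(\Delta_n(E,V))_{n\ge0}$ is bounded.
\end{Thm}

Let $\Omega_V$ be the set of points of $S_V$ whose full $T_1$-orbit is bounded.

\begin{Thm}[Cantat \cite{Can}; Damanik--Gorodetski--Yessen \cite{DGY}]\label{t.fib}
For every $V>0$, $\Omega_V$ is a compact, locally maximal, transitive hyperbolic set of $T_1|_{S_V}$. Its stable manifolds meet $\ell_V$ transversally.
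\end{Thm}

The next three facts are needed only for the corollaries.

\begin{itemize}
\item[(K1)] For $V>20$ we have $\dim_H\Sigma_{\alpha,V}>0$ for all irrational $\alpha$, and $\dim_H\Sigma_{\alpha,V}=1$ if $(a_1\cdots a_n)^{1/n}\to\infty$ \cite{LW}.

\item[(K2)] For $\alpha=\varphi^{-1}$, the function $V\mapsto\dim_H\Sigma_{\alpha,V}$ is real analytic on $(0,\infty)$ \cite{DGY,Po}. It tends to $1$ as $V\to0$ \cite{DG11} and to $0$ as $V\to\infty$ \cite{DEGT}.

\item[(K3)] For $\alpha=\varphi^{-1}$, the upper transport exponents $\tilde\alpha_u^\pm$ and the optimal H\"older exponent $\gamma$ of the integrated density of states are
$$
\tilde\alpha_u^\pm=\frac{\log\varphi}{\inf_p\chi(p)},\qquad \gamma=\frac{\log\varphi}{\sup_p\chi(p)}.
$$
Here $p$ runs over the periodic points of $T_1|_{S_V}$, and $\chi(p)$ is the positive Lyapunov exponent of $p$ \cite[Theorem~1.6]{DGY}.
\end{itemize}

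\subsection{Some Facts from Floquet Theory and Potential Theory}

\subsubsection{Periodic Approximants}\label{ss.floquet}
Let $n\ge1$. By Theorem~\ref{t.bist}, $2\Delta_n$ is the discriminant of a Schr\"odinger operator of period $q_n$, whose spectrum is
$$
\sigma_n(V)=\{E\in\R:|\Delta_n(E,V)|\le1\}.
$$
We recall the following from \cite[Chapter~5]{Si}. For every real $V$, the polynomial $2\Delta_n(\cdot,V)$ is monic of degree $q_n$ and has simple real zeros. Its $q_n-1$ critical points are therefore real, and they are non-degenerate local maxima of $|\Delta_n|$. At these points $|\Delta_n|\ge1$, with equality when $V=0$. The set $\sigma_n(V)$ consists of $q_n$ bands, each mapped bijectively onto $[-1,1]$ by $\Delta_n$. On the $i$-th band from the left, the integrated density of states of the periodic operator is
\begin{equation}\label{e.ids}
N^{(n)}_V(E)=\frac{i-1}{q_n}+\frac1{\pi q_n}\arccos\big((-1)^{q_n-i+1}\Delta_n(E,V)\big).
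\end{equation}

\subsubsection{Density of States}\label{ss.dos}
Let $\nu_{\alpha,V}$ be the density of states measure of $H_{\alpha,V,\omega}$, and let $N_{\alpha,V}$ be its distribution function. This measure has no atoms, and its support is $\Sigma_{\alpha,V}$. The normalized eigenvalue counting function of the restriction of $H_{\alpha,V,0}$ to $[1,q_n]$ converges to $N_{\alpha,V}$ and differs from $N_V^{(n)}$ by $O(1/q_n)$. Since $N_{\alpha,V}$ is continuous, $N_V^{(n)}\to N_{\alpha,V}$ uniformly. We write
$$
\dim_H\nu=\inf\{\dim_HX: X\text{ Borel},\ \nu(X)=1\}.
$$

\subsubsection{Energies}\label{ss.energy}
For $0<s<1$ let
$$
I_s(\mu)=\iint|E-E'|^{-s}\,d\mu(E)\,d\mu(E').
$$
This is lower semicontinuous under weak convergence of positive measures. Let $X\subset\R$ be a Borel set. If $s<\dim_HX$, then some probability measure with compact support in $X$ has $I_s(\mu)<\infty$. Conversely, the existence of such a measure implies $\dim_HX\ge s$; see \cite[Chapter~8]{Mat}. Finally, $I_s(\mu)\ge0$ for every finite signed measure with $I_s(|\mu|)<\infty$. Indeed, $|t|^{-s}$ is a positive multiple of $\int_0^\infty e^{-ut^2}u^{s/2-1}\,du$, and Gaussians are positive definite.

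\subsection{Hyperbolicity for All Couplings and All Frequencies}

Norms and angles in $\R^3$ are Euclidean.

\begin{Thm}\label{t.main}
For every $V>0$ there are a compact set $K_V\subset S_V$ and a constant $\kappa>0$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] Let $\mathbf a$ be any two-sided sequence of positive integers, and let $(p_n)_{n\in\Z}$ be a bounded orbit in $S_V$. Then the orbit lies in $K_V$. There is an invariant splitting $T_{p_n}S_V=E^s_n\oplus E^u_n$ into lines that form an angle of at least $\kappa$, such that for all $n\le m$,
\begin{align}
\|DT^{n,m}v\|&\ge\kappa\,q_{n,m}\|v\| &&\text{for } v\in E^u_n,\label{e.exp}\\
\|DT^{n,m}v\|&\le(\kappa\,q_{n,m})^{-1}\|v\| &&\text{for } v\in E^s_n.\label{e.con}
\end{align}
The lines $E^s_0$ and $E^u_0$ depend continuously on $(\mathbf a,p_0)$, with the product topology on sequences.

\item[{\rm(ii)}] Let $\alpha\in(0,1)$ be irrational and $E\in\Sigma_{\alpha,V}$. Then the orbit $(p_n)_{n\ge0}$ of $\ell_V(E)$ lies in $K_V$, and there is a unique invariant family of lines $E^s_n\subset T_{p_n}S_V$ satisfying \eqref{e.con}. The angle between $E^s_0$ and $\ell_V$ is at least $\kappa$, and vectors tangent to $\ell_V$ satisfy \eqref{e.exp} with $n=0$.
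\end{itemize}
\end{Thm}

The rate $q_{n,m}$ is that of the toral automorphisms which cover the maps $T_a$ at $V=0$. The constant $\kappa$ comes from a compactness argument and is not explicit.

\subsection{Monotonicity and Implications for the Spectrum}

\begin{Thm}\label{t.mono}
The following statements hold on the half-line $V>0$.
\begin{itemize}
\item[{\rm(i)}] For every irrational $\alpha\in(0,1)$ and every $n$ with $q_n\ge2$, the length of each band of $\sigma_n(V)$ is strictly decreasing in $V$.

\item[{\rm(ii)}] For every irrational $\alpha\in(0,1)$ and every Borel set $Y\subset[0,1]$, the function
$$
V\mapsto\dim_H\{E\in\Sigma_{\alpha,V}:N_{\alpha,V}(E)\in Y\}
$$
is non-increasing.

\item[{\rm(iii)}] Every periodic point of $T_1|_{S_V}$ has a continuation $p(V)$ to all $V>0$, and $\chi(p(V))$ is non-decreasing in $V$.
\end{itemize}
\end{Thm}

\begin{Cor}\label{c.all}
For every irrational $\alpha\in(0,1)$, both $\dim_H\Sigma_{\alpha,V}$ and $\dim_H\nu_{\alpha,V}$ are non-increasing functions of $V>0$. For every $V>0$ we have $\dim_H\Sigma_{\alpha,V}>0$, and $\dim_H\Sigma_{\alpha,V}=1$ if $(a_1\cdots a_n)^{1/n}\to\infty$.
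\end{Cor}

\begin{Cor}\label{c.fib}
For the Fibonacci Hamiltonian, $V\mapsto\dim_H\Sigma_{\alpha,V}$ is a strictly decreasing bijection of $(0,\infty)$ onto $(0,1)$. The exponents $\tilde\alpha_u^\pm$ and $\gamma$ are non-increasing in $V$.
\end{Cor}

\section{Properties of Bounded Orbits}\label{s.bounded}

The arguments in this section are variants of those in \cite{S87,BIST}. Fix $V>0$. Let $K_V$ be the set of $(x,y,z)\in S_V$ for which at least one of the pairs
$$
(y,z),\qquad(x,z),\qquad(y,\,2yz-x)
$$
lies in $[-1,1]^2$. The function $G$ is symmetric and invariant under $x\mapsto2yz-x$. By \eqref{e.G}, if two coordinates of a point of $S_V$ lie in $[-1,1]$, then the third has modulus at most $2+V/2$. Hence $K_V$ is compact. On $K_V$ we have
\begin{equation}\label{e.K}
\min\{|y|,|z|\}\le1,\qquad\min\{|x|,|y|\}\le1,\qquad\min\{|z|,|2yz-x|\}\le1.
\end{equation}
Consider also the open set
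$$
\cE=\{(x,y,z):|y|>1,\ |x|>1,\ |x|>|z|\}.
$$

\begin{Lm}\label{l.escape}
We have $T_a(\cE)\subset\cE$ for all $a$. Along an orbit that enters $\cE$, $|y_n|\to\infty$ as $n\to\infty$.
\end{Lm}

\begin{proof}
For a point of $\cE$, \eqref{e.t} gives $|t_{j+1}|>|y||t_j|$ for all $j\ge1$, by induction. So the image $(x',y',z')=(t_{a+1},t_a,y)$ satisfies $|y'|\ge|x|>1$ and $|x'|>|y||y'|>|z'|>1$. It therefore lies in $\cE$. Along an orbit in $\cE$ we get $|y_{n+2}|\ge|x_{n+1}|>|y_n||y_{n+1}|$, which proves the second claim.
\end{proof}

\begin{Lm}\label{l.K}
Let $(p_n)$ be either a bounded two-sided orbit in $S_V$, or a one-sided orbit that starts on $\ell_V$ and never enters $\cE$. Then $p_n\in K_V$ for all $n$.
\end{Lm}

\begin{proof}
In both cases the orbit avoids $\cE$. Suppose that $|z_n|>1$. In the one-sided case this forces $n\ge1$, so $p_{n-1}$ is defined. Let $(t_j)$ be the sequence \eqref{e.t} associated with $p_{n-1}$, and let $a=a_n$. Then
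$$
t_0=z_{n-1},\qquad t_{a-1}=2y_nz_n-x_n,\qquad t_a=y_n.
$$
Since $|y_{n-1}|=|z_n|>1$, the sequence $|t_j|$ is convex.

We first show that $|y_n|$ and $|z_n|$ cannot both exceed $1$. If they did, then $|x_n|\le|z_n|$ because $p_n\notin\cE$. Hence $|t_{a-1}|>|y_n||z_n|>|t_a|$, and convexity gives
$$
|z_{n-1}|\ge|t_{a-1}|>|z_n||z_{n+1}|.
$$
In particular $|y_{n-1}|$ and $|z_{n-1}|$ both exceed $1$, and the argument can be repeated. In the two-sided case we obtain $|z_k|\to\infty$ as $k\to-\infty$. In the one-sided case we obtain $|z_0|>1$. Both are impossible.

Now if $|y_n|,|z_n|\le1$, then $p_n\in K_V$. If $|y_n|>1$, then $|z_n|\le1$, and $|x_n|\le1$ because $p_n\notin\cE$. If $|z_n|>1$, then $|t_a|\le1$ and $|t_0|\le1$ by the previous paragraph, so $|2y_nz_n-x_n|\le1$ by convexity. In each case $p_n\in K_V$.
\end{proof}

\begin{Lm}\label{l.cover}
If $E\in\Sigma_{\alpha,V}$, then the orbit of $\ell_V(E)$ lies in $K_V$, and $E\in\sigma_n(V)\cup\sigma_{n+1}(V)$ for all $n\ge1$. If $E\notin\Sigma_{\alpha,V}$, then some neighborhood of $E$ is disjoint from $\sigma_n(V)$ for all large $n$.
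\end{Lm}

\begin{proof}
By Theorem~\ref{t.bist} and the two lemmas above, $E\in\Sigma_{\alpha,V}$ exactly when the orbit avoids $\cE$, and in that case it lies in $K_V$. The first claim now follows from \eqref{e.K}. The second holds because $\cE$ is open and forward invariant.
\end{proof}

\section{The Structure of the Invariant Cone Field}\label{s.cone}

\subsection{The Light Cone}

On the space $\mathfrak g$ of real traceless $2\times2$ matrices, put $\langle X,Y\rangle=-\frac12\Tr XY$. This form has signature $(1,2)$, and $\langle X,X\rangle=\det X$. Let
$$
\cF=\left\{\begin{pmatrix}h&-k\\l&-h\end{pmatrix}:k,l\ge0,\ kl\ge h^2\right\}
$$
be the closed forward light cone, so that $\{\det X\ge0\}=\cF\cup-\cF$. We call $X$ \emph{null} if $\det X=0$. We use the following elementary facts.

\begin{itemize}
\item[(L1)] $\cF$ is a closed convex cone that contains no line. Conjugation by $g\in\GL$ maps $\cF$ to $\operatorname{sgn}(\det g)\cF$.

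\item[(L2)] For non-zero $X,Y\in\cF$ we have $\langle X,Y\rangle\ge0$, with equality only if $X$ and $Y$ are null and proportional.

\item[(L3)] For $X,Y\in\cF$ we have $\sqrt{\det(X+Y)}\ge\sqrt{\det X}+\sqrt{\det Y}$. If $X+Y$ lies on a null ray, then $X$ and $Y$ lie on that ray.
\end{itemize}

For $W\in\SL$ let $\widehat W=W-\frac12(\Tr W)I$. Then $\det\widehat W=1-(\frac12\Tr W)^2$. In particular,
\begin{equation}\label{e.ell}
|\Tr W|\le2\quad\Longrightarrow\quad\widehat W\in\cF\cup-\cF.
\end{equation}
Put $\Gamma=G\circ\tau$. If $\tau(A,B)=(x,y,z)$, then $\langle\widehat A,\widehat B\rangle=yz-x$. By \eqref{e.G} and Fricke's commutator identity,
\begin{equation}\label{e.Gamma}
\Gamma(A,B)=\langle\widehat A,\widehat B\rangle^2-\det\widehat A\,\det\widehat B
=\tfrac14\big(\Tr(A^{-1}B^{-1}AB)-2\big).
\end{equation}
Throughout, given a pair $(A,B)$, we write
$$
C=BA^{-1},\qquad D=AB.
$$
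Then $\frac12\Tr C=2yz-x$. Each of $(A,C)$, $(C,A)$, and $(B,D)$ determines $(A,B)$ and has the same value of $\Gamma$. If $\Gamma>0$, then by \eqref{e.Gamma} the two matrices of such a pair have no common eigenvector, and neither equals $\pm I$. They do not preserve a common null ray under conjugation either, since the kernel of a non-zero null matrix is a line in $\R^2$.

\begin{Lm}\label{l.lift}
Every point of $\{G>0\}$ has a preimage under $\tau$, and any two preimages are conjugate by an element of $\GL$. The map $\tau$ is a submersion on $\{\Gamma>0\}$. There is a compact set $\cM\subset\SL^2$ with $\tau(\cM)=K_V$.
\end{Lm}

\begin{proof}
The condition $\tau(A,B)=(x,y,z)$ says that $A=zI+\widehat A$ and $B=yI+\widehat B$, where $\widehat A,\widehat B\in\mathfrak g$ have the Gram matrix
$$
\begin{pmatrix}1-z^2&yz-x\\yz-x&1-y^2\end{pmatrix}.
$$
This matrix has determinant $-G<0$. It is therefore realized by two vectors in the plane $\{h=0\}$, which has signature $(1,1)$. Its eigenvalues are simple, so the vectors can locally be chosen to depend smoothly on $(x,y,z)$. Thus $\tau$ has smooth local sections, and $\cM$ exists.

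Two realizations span non-degenerate planes, so they differ by an isometry of $\mathfrak g$. Composing with the reflection in one of these planes if necessary, we may take the isometry to have determinant one. Every such isometry is a conjugation by an element of $\GL$. Conjugating the local sections, we obtain one through every point of $\{\Gamma>0\}$.
\end{proof}

\subsection{Admissible Vectors}

Let $\xi$ be a tangent vector to $\SL^2$ at $(A,B)$, and denote differentiation along $\xi$ by a dot. For a word $W$ in $A^{\pm1},B^{\pm1}$ put $\xi(W)=W^{-1}\dot W\in\mathfrak g$. Then
\begin{equation}\label{e.cocycle}
\xi(UW)=W^{-1}\xi(U)W+\xi(W),\qquad\xi(W^{-1})=-W\xi(W)W^{-1},
\end{equation}
and
\begin{equation}\label{e.trace}
\tfrac12\Tr\dot W=-\langle\widehat W,\xi(W)\rangle.
\end{equation}
We call $\xi$ \emph{admissible} if
$$
\xi(A)\in\cF,\qquad\xi(C)\in\cF,\qquad d\Gamma(\xi)=0.
$$
For $p\in S_V$, choose $(A,B)\in\tau^{-1}(p)$ and define
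$$
\cC_p=\{\pm d\tau(\xi):\xi\text{ is admissible at }(A,B)\}\subset T_pS_V.
$$
By Lemma~\ref{l.lift} and (L1), this cone does not depend on the choice of $(A,B)$.

\begin{Lm}\label{l.inv}
The diffeomorphism $(A,B)\mapsto(B,AB^a)$ takes admissible vectors to admissible vectors. Hence $DT_a(\cC_p)\subset\cC_{T_a(p)}$. For $p\in\ell_V$, the direction of $\ell_V$ lies in $\cC_p$.
\end{Lm}

\begin{proof}
Let $\xi$ be admissible. Since $B=CA$, \eqref{e.cocycle} shows that $\xi(B)\in\cF$, and then that $\xi(W)\in\cF$ for every positive word $W$ in $A,B$. For the new pair, the roles of $A$ and $C$ are played by the positive words $B$ and $AB^{a-1}$. The function $\Gamma$ is unchanged by \eqref{e.semi}. This proves the first two claims.

At $(A,B)=(M_{-1},M_0)$, the vector $\xi=-\partial_E$ satisfies $d\Gamma(\xi)=0$, $\xi(A)=0$, and $\xi(B)=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)\in\cF$. Hence $\xi(C)=A\xi(B)A^{-1}\in\cF$, and $\xi$ is admissible.
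\end{proof}

The cones are controlled by the following estimate.

\begin{Prop}\label{p.key}
For every $V>0$ there is $\kappa_0>0$ such that the following holds for every sequence $\mathbf a$ and all $n\le m$. Suppose that $p$ and $T^{n,m}(p)$ belong to $K_V$. Let $f$ be one of the functions $x\circ T^{n,m}$ and $y\circ T^{n,m}$ on $\R^3$, and assume that $|f(p)|\le1$. Then $\cC_p\ne\{0\}$, and
\begin{align}
|df_p(v)|&\ge\kappa_0\|df_p\|\,\|v\|\qquad\text{for all }v\in\cC_p,\label{e.angle}\\
\|df_p\|&\ge\kappa_0\,q_{n,m}.\label{e.growth}
\end{align}
\end{Prop}

By \eqref{e.K}, at least one of the two functions satisfies $|f(p)|\le1$. The proposition will be proved in Section~\ref{s.key}.

\section{Proof of Theorem~\ref{t.main} Assuming Proposition~\ref{p.key}}\label{s.main}

In this section and the next, constants implied by $\lesssim$ and $\gtrsim$ depend only on $V$. By Lemmas~\ref{l.K} and~\ref{l.cover}, the orbits in both parts of the theorem lie in $K_V$. For each $m$, let $u_m$ be one of the coordinate functions $x,y$ with $|u_m(p_m)|\le1$, and put $f^{n,m}=u_m\circ T^{n,m}$.

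\medskip
\noindent\textit{Expansion.} For $v\in\cC_{p_n}$, Proposition~\ref{p.key} gives
\begin{equation}\label{e.coneexp}
\|DT^{n,m}v\|\ge|df^{n,m}(v)|\ge\kappa_0^2\,q_{n,m}\|v\|.
\end{equation}

\medskip
\noindent\textit{The stable lines.} Since $\cC_{p_n}\ne\{0\}$, the kernel of $df^{n,m}$ in $T_{p_n}S_V$ is a line $L_{n,m}$. For fixed $m$, these lines are mapped to one another by the dynamics. Choose a sequence $m\to\infty$ along which $L_{0,m}$ converges. Along this sequence $L_{n,m}$ converges for every $n$, and the limits $E_n^s$ form an invariant family.

By \eqref{e.angle}, a unit vector $v\in\cC_{p_n}$ has distance at least $\kappa_0$ from $L_{n,m}$. Passing to the limit, we get
\begin{equation}\label{e.sin}
\sin\angle(v,E_n^s)\ge\kappa_0\qquad\text{for all non-zero }v\in\cC_{p_n}.
\end{equation}

Each $T_a$ preserves $G$ and has Jacobian $\pm1$. It therefore preserves, up to sign, the area form $\det(\nabla G,v,w)/\|\nabla G\|^2$ on $S_V$. On $K_V$ this form is comparable to Euclidean area. Take $w\in E^s_n$ and a unit vector $v\in\cC_{p_n}$. By Lemma~\ref{l.inv} and by \eqref{e.sin} at time $m$,
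$$
\|DT^{n,m}v\|\,\|DT^{n,m}w\|\lesssim\|w\|.
$$
Together with \eqref{e.coneexp}, this proves \eqref{e.con} for a suitable $\kappa$.

Every vector outside $E^s_n$ is the sum of a vector in $E^s_n$ and a non-zero vector in $\cC_{p_n}$. Hence $E^s_n$ is exactly the set of vectors with bounded forward images, which gives uniqueness. Since the direction of $\ell_V$ lies in the cone, part (ii) follows from \eqref{e.coneexp} and \eqref{e.sin}.

\medskip
\noindent\textit{The unstable lines.} Suppose now that the orbit is two-sided. For each $k\ge0$, choose a line in $\cC_{p_{-k}}$ and map it to $T_{p_0}S_V$. Let $E^u_0$ be a limit point of these lines as $k\to\infty$, and define $E^u_n$ by invariance. By Lemma~\ref{l.inv}, $E^u_n$ lies in the closure of $\cC_{p_n}$ for every $n\in\Z$. So \eqref{e.coneexp} and \eqref{e.sin} give \eqref{e.exp} and the bound on the angle.

It follows from \eqref{e.exp} and \eqref{e.con} that $E^u_n$ is exactly the set of vectors with bounded backward images. If a sequence of pairs $(\mathbf a,p_0)$ converges, then each $a_n$ is eventually constant, so any limit of the corresponding splittings again satisfies \eqref{e.exp} and \eqref{e.con}. By uniqueness it is the splitting of the limit orbit. This gives continuity and completes the proof of Theorem~\ref{t.main}. \qed

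\section{Proof of Proposition~\ref{p.key}}\label{s.key}

\subsection{Positivity of Derivatives of Traces}

Call $(P,Q)\in\cF\times\cF$ a \emph{positive cycle} for $(A,B)$ if
\begin{equation}\label{e.cycle}
BPB^{-1}+DQD^{-1}=P+Q.
\end{equation}

\begin{Lm}\label{l.cycle}
Let $W$ be a positive word in $B$ and $D$, and suppose that $|\Tr W|\le2$ at $(A,B)$. Then there are a positive cycle $(P,Q)$ and a sign such that, for all tangent vectors $\xi$ at $(A,B)$,
$$
\tfrac12\Tr\dot W=\pm\big(\langle P,\xi(B)\rangle+\langle Q,\xi(D)\rangle\big).
$$
If $W$ is a single letter, then $\|P\|+\|Q\|=\|\widehat W\|$.
\end{Lm}

\begin{proof}
Write $W=L_1\cdots L_N$ with $L_i\in\{B,D\}$, and put $S_i=L_{i+1}\cdots L_N$. By \eqref{e.ell} we can choose $\epsilon=\pm1$ with $\epsilon\widehat W\in\cF$. Then $X_i=\epsilon S_i\widehat WS_i^{-1}\in\cF$. By \eqref{e.cocycle} and \eqref{e.trace},
$$
\tfrac12\Tr\dot W=-\epsilon\sum_{i=1}^N\langle X_i,\xi(L_i)\rangle.
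$$
Let $P$ be the sum of the $X_i$ with $L_i=B$, and let $Q$ be the sum of those with $L_i=D$. Since $L_iX_iL_i^{-1}=X_{i-1}$ and $X_0=X_N$, the relation \eqref{e.cycle} holds.
\end{proof}

\begin{Lm}\label{l.pos}
Suppose that $\Gamma(A,B)>0$, that $\xi\ne0$ is admissible, and that $(P,Q)\ne(0,0)$ is a positive cycle. Then
$$
\langle P,\xi(B)\rangle+\langle Q,\xi(D)\rangle>0.
$$
\end{Lm}

\begin{proof}
By \eqref{e.cocycle},
\begin{equation}\label{e.BD}
\xi(B)=A^{-1}\xi(C)A+\xi(A),\qquad\xi(D)=B^{-1}\xi(A)B+\xi(B).
\end{equation}
So $\xi(B)$ and $\xi(D)$ are non-zero elements of $\cF$, and both terms in the sum are non-negative. Assume that both vanish.

Suppose first that $P\ne0$ and $Q\ne0$. By (L2), $P$ and $\xi(B)$ lie on a common null ray, and so do $Q$ and $\xi(D)$. By \eqref{e.BD} and (L3), the two rays coincide. By \eqref{e.cycle} and (L3), $BPB^{-1}$ and $DQD^{-1}$ lie on this ray too. Thus $B$ and $D$ preserve a common null ray, which is impossible since $\Gamma>0$.

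Suppose next that $Q=0$. Then $P\ne0$ commutes with $B$ by \eqref{e.cycle}, so it is proportional to $\widehat B$. By (L2), $\widehat B$ is null and $\xi(B)$ is proportional to it. By \eqref{e.BD} and (L3), $\xi(A)$ is also a multiple of $\widehat B$. In the same way, if $P=0$, then $\widehat D$ is null, and $\xi(D)$ and $\xi(B)$ are multiples of it.

Let $(U,W)=(A,B)$ if $Q=0$, and let $(U,W)=(B,D)$ if $P=0$. In both cases
$$
W=\epsilon I+\widehat W,\qquad\widehat W^2=0,\qquad\xi(U)=s\widehat W,\qquad\xi(W)=t\widehat W,
$$
with $\epsilon=\pm1$ and $t\ne0$. Thus $\dot U=sU\widehat W$ and $\dot W=\epsilon t\widehat W$. It follows that $\det\widehat W$ and its derivative along $\xi$ both vanish. It also follows that the derivative of $\langle\widehat U,\widehat W\rangle=-\frac12\Tr(U\widehat W)$ equals $\epsilon t\langle\widehat U,\widehat W\rangle$. Applying \eqref{e.Gamma} to $(U,W)$, we get
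$$
d\Gamma(\xi)=2\epsilon t\langle\widehat U,\widehat W\rangle^2=2\epsilon t\,\Gamma(A,B)\ne0.
$$
This contradicts admissibility.
\end{proof}

Put $|\xi|=\|\xi(A)\|+\|\xi(B)\|$. Consider all $(A,B,\xi,P,Q)$ such that $(A,B)\in\cM$, $\xi$ is admissible with $|\xi|=1$, and $(P,Q)$ is a positive cycle with $\|P\|+\|Q\|=1$. These form a compact set. By Lemma~\ref{l.pos} and homogeneity,
\begin{equation}\label{e.unif}
\langle P,\xi(B)\rangle+\langle Q,\xi(D)\rangle\gtrsim|\xi|\,(\|P\|+\|Q\|)
\end{equation}
for all $(A,B)\in\cM$, all admissible $\xi$, and all positive cycles. This estimate involves no partial quotients, which is why $\kappa$ does not depend on the frequency.

\subsection{Expansion of Admissible Vectors}

\begin{Lm}\label{l.twist}
For every $(A,B)\in\cM$ there is an admissible vector $\xi^0$ with $|\xi^0|\lesssim1$ and $\det\xi^0(B)\ge V^2/4$.
\end{Lm}

\begin{proof}
By \eqref{e.K}, one of $A$ and $C$ has half-trace $u\in[-1,1]$. Call it $U$, and call the other one $W$. Define $\xi^0$ by
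$$
\xi^0(U)=0,\qquad\xi^0(W)=\pm\tfrac12\big(\widehat U+W^{-1}\widehat UW\big),
$$
with the sign chosen so that $\pm\widehat U\in\cF$. Then $\xi^0(W)\in\cF$ and $|\xi^0|\lesssim1$. The two summands are the velocities of the deformations $(U,We^{t\widehat U})$ and $(U,e^{t\widehat U}W)$. Both deformations preserve the trace of the commutator, so $\xi^0$ is admissible.

By \eqref{e.Gamma},
$$
1+2\Gamma=\tfrac12\Tr(U^{-1}W^{-1}UW)=u^2+\langle\widehat U,W^{-1}\widehat UW\rangle.
$$
Therefore
$$
\det\xi^0(W)=\tfrac12\big(\det\widehat U+\langle\widehat U,W^{-1}\widehat UW\rangle\big)=1-u^2+\Gamma\ge V^2/4.
$$
Finally, $\xi^0(B)$ is conjugate to $\xi^0(W)$ by \eqref{e.BD}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
Choose $(A,B)\in\cM$ with $\tau(A,B)=p$. Define words by $W_{n-1}=A$, $W_n=B$, and $W_{k+1}=W_{k-1}W_k^{a_{k+1}}$. By \eqref{e.semi}, $f\circ\tau=\frac12\Tr W$, where $W$ is $W_m$ or $W_{m-1}W_m$. Since $W_{n+1}=DB^{a_{n+1}-1}$, the word $W$ is a positive word in $B$ and $D$. Let $(P,Q)$ be the positive cycle given by Lemma~\ref{l.cycle}.

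As $\tau$ is a submersion on the compact set $\cM$, every $v\in\R^3$ has the form $d\tau(\xi)$ with $|\xi|\lesssim\|v\|$. Hence $\|df_p\|\lesssim\|P\|+\|Q\|$. If $\xi$ is admissible and $v=\pm d\tau(\xi)$, then $\|v\|\lesssim|\xi|$, and \eqref{e.unif} yields
$$
|df_p(v)|\gtrsim|\xi|\,(\|P\|+\|Q\|)\gtrsim\|v\|\,\|df_p\|.
$$
This is \eqref{e.angle}.

Now let $\xi^0$ be as in Lemma~\ref{l.twist}, and put $v^0=d\tau(\xi^0)\in\cC_p$. The word $W_m$ is a positive word in $A,B$ that contains the letter $B$ exactly $q_{n,m}$ times. By \eqref{e.cocycle} and (L3),
$$
\sqrt{\det\xi^0(W_m)}\ge q_{n,m}V/2.
$$
Since $T^{n,m}(p)\in K_V$, the pair $(W_{m-1},W_m)$ is conjugate to a pair $(A',B')\in\cM$. By Lemma~\ref{l.inv} and (L1), $\xi^0$ is carried, up to sign, to an admissible vector $\xi'$ at $(A',B')$. Conjugation preserves determinants, so
$$
|\xi'|\gtrsim\sqrt{\det\xi'(B')}\gtrsim q_{n,m}.
$$
The same conjugation takes $W$ to $W'=B'$ or $W'=A'B'$. Here $\|\widehat{W'}\|\gtrsim1$, because $\cM$ is compact and $W'\ne\pm I$. Apply Lemma~\ref{l.cycle} and \eqref{e.unif} at $(A',B')$ to the one-letter word $W'$. We obtain
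$$
|df_p(v^0)|\gtrsim|\xi'|\,\|\widehat{W'}\|\gtrsim q_{n,m}.
$$
In particular $v^0\ne0$. Since $\|v^0\|\lesssim1$, \eqref{e.growth} follows.
\end{proof}

\section{Proof of Theorem~\ref{t.mono} and Its Corollaries}\label{s.mono}

\subsection{The Motion of the Bands}

Fix $\alpha$ and $n$ with $q=q_n\ge2$, and write $\Delta=\Delta_n$. The critical points $c_1(V)<\dots<c_{q-1}(V)$ of $\Delta(\cdot,V)$ are non-degenerate, so they depend smoothly on $V\in\R$. The next lemma is the heart of the argument.

\begin{Lm}\label{l.crit}
For all $V>0$ and all $j$, we have $\Delta\cdot\partial_V\Delta>0$ at $(c_j(V),V)$.
\end{Lm}

\begin{proof}
We first show that $\partial_E\Delta$ and $\partial_V\Delta$ have no common zero with $V>0$. Let $f=y\circ T^{0,n}$, so that $\Delta(E,V)=f(\ell_V(E))$. The map $(E,V)\mapsto\ell_V(E)$ is an affine parametrization of the plane $\{z=1\}$. At a common zero we would therefore have $df=\beta\,dz$ for some $\beta$. Moreover $\beta\ne0$, because $T^{0,n}$ is a diffeomorphism of $\R^3$.

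The map $(M_{-1},M_0)\mapsto(M_{n-1},M_n)$ given by the recursion is a diffeomorphism of $\SL^2$. Hence there is a tangent vector $\xi$ at $(M_{-1},M_0)$ with
$$
\xi(M_n)=0,\qquad\xi(M_{n-1})\in\operatorname{int}\cF.
$$
We have $M_{k-1}=M_{k+1}M_k^{-a_{k+1}}$. By \eqref{e.cocycle}, $\xi(M_{k-1})$ is the sum of a conjugate of $\xi(M_{k+1})$ and $a_{k+1}$ conjugates of $-\xi(M_k)$, all conjugations being by elements of $\SL$. Downward induction gives
$$
(-1)^{n-1-k}\xi(M_k)\in\operatorname{int}\cF\qquad\text{for }-1\le k\le n-1.
$$
Since $V>0$, the matrix $\widehat M_{-1}$ is a non-zero element of $\cF$. So \eqref{e.trace} and (L2) show that $dz(d\tau(\xi))\ne0$. On the other hand, $df(d\tau(\xi))=0$ because $\xi(M_n)=0$. This contradicts $df=\beta\,dz$.

Now consider $\eta_j(V)=|\Delta(c_j(V),V)|$. Its derivative is $\operatorname{sgn}(\Delta)\,\partial_V\Delta$, evaluated at $(c_j(V),V)$. We have just shown that this does not vanish, so it has constant sign on $(0,\infty)$. By Section~\ref{ss.floquet}, $\eta_j(V)\ge1=\eta_j(0)$. Hence the sign is positive.
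\end{proof}

In particular, for $V>0$ all critical values of $\Delta$ have modulus greater than $1$, and the bands are disjoint. Let $g_{i,V}$ be the inverse of the restriction of $\Delta(\cdot,V)$ to the $i$-th band. It is smooth in $(t,V)\in[-1,1]\times(0,\infty)$, and $E(V)=g_{i,V}(t)$ solves
$$
\frac{dE}{dV}=-\frac{\partial_V\Delta}{\partial_E\Delta}(E,V).
$$
As polynomials in $E$, the numerator has degree at most $q-1$, and the denominator has degree $q-1$ and simple zeros $c_j$. By partial fractions,
\begin{equation}\label{e.loewner}
\frac{dE}{dV}=\rho_0(V)+\sum_{j=1}^{q-1}\frac{\rho_j(V)}{E-c_j(V)},\qquad
\rho_j=-\frac{\partial_V\Delta}{\partial_E^2\Delta}(c_j,V)\quad(j\ge1).
\end{equation}
Since $\Delta\cdot\partial_E^2\Delta<0$ at $c_j$, Lemma~\ref{l.crit} gives $\rho_j>0$ for all $j\ge1$. Thus, up to a translation, \eqref{e.loewner} is a chordal Loewner equation.

Two distinct solutions $E(V),E'(V)\in\sigma_n(V)$ satisfy
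\begin{equation}\label{e.two}
\frac d{dV}\log|E-E'|=-\sum_{j=1}^{q-1}\frac{\rho_j}{(E-c_j)(E'-c_j)}.
\end{equation}
If $E$ and $E'$ lie in the same band, every term of the sum is positive. Taking them to be the endpoints of a band proves Theorem~\ref{t.mono}~(i). Letting $E'\to E$, we also see that
\begin{equation}\label{e.der}
V\mapsto|g_{i,V}'(t)|\quad\text{is decreasing for every }t\in[-1,1].
\end{equation}

\subsection{Monotonicity of the Dimension}

Points in different bands may move apart as $V$ grows, but energies are still monotone. Fix $0<V_1<V_2$. For $V\in[V_1,V_2]$, define $\Phi_{n,V}:\sigma_n(V_2)\to\sigma_n(V)$ by
$$
\Phi_{n,V}(g_{i,V_2}(t))=g_{i,V}(t).
$$

\begin{Lm}\label{l.energy}
Let $0<s<1$, and let $\mu$ be a finite positive measure on $\sigma_n(V_2)$ with $I_s(\mu)<\infty$. Then $I_s((\Phi_{n,V_1})_*\mu)\le I_s(\mu)$.
\end{Lm}

\begin{proof}
Put $\mu_V=(\Phi_{n,V})_*\mu$. For $V\in[V_1,V_2]$, the points $c_j(V)$ stay at a positive distance from $\sigma_n(V)$, so the right-hand side of \eqref{e.two} is bounded. The maps $\Phi_{n,V}$ are therefore uniformly bi-Lipschitz, and we may differentiate
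$$
I_s(\mu_V)=\iint|\Phi_{n,V}(E)-\Phi_{n,V}(E')|^{-s}\,d\mu(E)\,d\mu(E')
$$
under the integral sign. By \eqref{e.two},
$$
\frac d{dV}I_s(\mu_V)=s\sum_{j=1}^{q-1}\rho_j\iint|E-E'|^{-s}\,\frac{d\mu_V(E)}{E-c_j}\,\frac{d\mu_V(E')}{E'-c_j}.
$$
Each double integral is the energy of a signed measure with bounded density with respect to $\mu_V$. It is non-negative by Section~\ref{ss.energy}. Hence $I_s(\mu_{V_1})\le I_s(\mu_{V_2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.mono}~(ii)]
Write $X_V=\Sigma_{\alpha,V}\cap N_{\alpha,V}^{-1}(Y)$, and suppose that $0<s<\dim_HX_{V_2}$. It suffices to show that $\dim_HX_{V_1}\ge s$.

Choose a probability measure $\mu$ with compact support in $X_{V_2}$ and $I_s(\mu)<\infty$. By Lemma~\ref{l.cover}, $\mu(\sigma_n(V_2))\ge\frac12$ for infinitely many $n$. For these $n$, put
$$
\tilde\mu_n=(\Phi_{n,V_1})_*\big(\mu|_{\sigma_n(V_2)}\big).
$$
These measures are supported in $[-2,2+V_1]$ and have mass between $\frac12$ and $1$. By Lemma~\ref{l.energy}, $I_s(\tilde\mu_n)\le I_s(\mu)$. A subsequence converges weakly to a measure $\tilde\mu\ne0$ with $I_s(\tilde\mu)<\infty$.

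Let $\tilde E\in\supp\tilde\mu$. Along a further subsequence, there are points $E_n\in\supp\mu\cap\sigma_n(V_2)$ such that $\tilde E_n=\Phi_{n,V_1}(E_n)\to\tilde E$ and $E_n\to E\in\supp\mu$. Since $\tilde E_n\in\sigma_n(V_1)$, Lemma~\ref{l.cover} gives $\tilde E\in\Sigma_{\alpha,V_1}$. By \eqref{e.ids},
$$
N^{(n)}_{V_1}(\tilde E_n)=N^{(n)}_{V_2}(E_n).
$$
The uniform convergence in Section~\ref{ss.dos} now gives $N_{\alpha,V_1}(\tilde E)=N_{\alpha,V_2}(E)\in Y$. Thus $\supp\tilde\mu\subset X_{V_1}$, and so $\dim_HX_{V_1}\ge s$.
\end{proof}

\subsection{Monotonicity of the Lyapunov Exponents}

\begin{proof}[Proof of Theorem~\ref{t.mono}~(iii)]
Here $a_n\equiv1$. All periodic points of $T_1|_{S_V}$ are hyperbolic. They lie in $K_V$, which is bounded locally uniformly in $V$. By the implicit function theorem, the set $\{(V,p):V>0,\ p\in S_V,\ T_1^k(p)=p\}$ is a covering space of $(0,\infty)$ for each $k$. This gives the continuation $p(V)$. It suffices to prove that $\chi(p(V))$ is non-decreasing near any given $V_0>0$.

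We claim that some point on the orbit of $p(V_0)$ has $|y|<1$. Suppose not, and take a point $(x,y,z)$ of the orbit with $|y|$ maximal. The numbers $x$, $z$, and $2yz-x$ are $y$-coordinates of points of the orbit. Hence
$$
2|y|\le2|yz|\le|x|+|2yz-x|\le2|y|.
$$
This forces $|z|=1$ and $x=yz$. Then $G=0$ by \eqref{e.G}, a contradiction.

The spectrum is non-empty and $\Omega_{V_0}$ is locally maximal. So $\ell_{V_0}$ meets the stable manifold of some point of $\Omega_{V_0}$, and it does so transversally by Theorem~\ref{t.fib}. By transitivity, the stable manifold of the orbit of $p(V_0)$ contains a dense subset of $\Omega_{V_0}$. Therefore it too meets $\ell_{V_0}$ transversally.

This intersection persists. There are thus a compact interval $J$ around $V_0$ and a continuous function $E(V)$ on $J$ such that the orbit of $\ell_V(E(V))$ converges to the orbit of $p(V)$, uniformly in $V\in J$. By the claim, after shrinking $J$ we find $\delta>0$ and an infinite set $\mathcal N$ of integers such that
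$$
|\Delta_n(E(V),V)|\le1-\delta\qquad\text{for all }V\in J,\ n\in\mathcal N.
$$

Fix $n\in\mathcal N$. By continuity, the index $i$ of the band of $\sigma_n(V)$ that contains $E(V)$ is the same for all $V\in J$. The polynomial $\Delta_n(\cdot,V)$ has no critical value in the unit disk, so $g_{i,V}$ extends to a univalent function on that disk. By Koebe's distortion theorem, $|g'_{i,V}(t)/g'_{i,V}(0)|$ is bounded above and below for $|t|\le1-\delta$, by positive constants that depend only on $\delta$. Together with \eqref{e.der}, this gives
\begin{equation}\label{e.compare}
|\partial_E\Delta_n(E(V_1),V_1)|\le C_\delta\,|\partial_E\Delta_n(E(V_2),V_2)|
\end{equation}
for $V_1<V_2$ in $J$, with $C_\delta$ independent of $n$.

Let $v=\partial_E\ell_V$ at $E(V)$. The number $\partial_E\Delta_n(E(V),V)$ is the $y$-component of $DT_1^nv$, and this vector lies in $\cC_{p_n}$ by Lemma~\ref{l.inv}. For $n\in\mathcal N$, the estimate \eqref{e.angle} with $m=n$ and $f=y$ gives
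$$
\kappa_0\|DT_1^nv\|\le|\partial_E\Delta_n(E(V),V)|\le\|DT_1^nv\|.
$$
Since $v$ is transversal to the stable manifold, $\frac1n\log\|DT_1^nv\|\to\chi(p(V))$. Letting $n\to\infty$ through $\mathcal N$ in \eqref{e.compare}, we obtain $\chi(p(V_1))\le\chi(p(V_2))$.
\end{proof}

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{c.all}]
The choice $Y=[0,1]$ in Theorem~\ref{t.mono}~(ii) shows that $\dim_H\Sigma_{\alpha,V}$ is non-increasing. The last two assertions then follow from (K1).

The function $N_{\alpha,V}$ maps $\nu_{\alpha,V}$ to Lebesgue measure on $[0,1]$. It is injective on $\Sigma_{\alpha,V}$ once the countably many endpoints of gaps are removed. Hence
$$
\dim_H\nu_{\alpha,V}=\inf_Y\,\dim_H\big(\Sigma_{\alpha,V}\cap N_{\alpha,V}^{-1}(Y)\big),
$$
where $Y$ runs over the Borel subsets of $[0,1]$ of full Lebesgue measure. This is an infimum of non-increasing functions of $V$.
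\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.fib}]
By Corollary~\ref{c.all} and (K2), the dimension is non-increasing, real analytic, and non-constant. It is therefore strictly decreasing, and the limits in (K2) determine its range. The statement about $\tilde\alpha_u^\pm$ and $\gamma$ follows from Theorem~\ref{t.mono}~(iii) and (K3).
\end{proof}

\end{document}
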